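\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\title{On the size of the cut locus for nonholonomic distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Cut}{\mathrm{Cut}}

\begin{document}

\maketitle

\begin{abstract}
Let $\bar x$ be a point of a smooth complete sub-Riemannian manifold $M$ of dimension $n$. We prove that the cut locus of $\bar x$ has locally finite $(n-1)$-dimensional Hausdorff measure in the open subset of $M\setminus\{\bar x\}$ where the distance from $\bar x$ is locally Lipschitz, hence in all of $M\setminus\{\bar x\}$ if no nontrivial singular path is minimizing. If the distribution has step two, the measure is also finite near $\bar x$. Examples show that it can be infinite near a singular minimizing path, and near $\bar x$ even when there is no such path. This settles the problem, raised by Rifford and Tr\'elat, of extending the finiteness theorem of Itoh--Tanaka and Li--Nirenberg to sub-Riemannian geometry. The Riemannian proof rests on the Lipschitz continuity of the cut time, which fails here: for contact distributions we show that the optimal H\"older exponent is $1/3$. Our argument combines a Jacobian estimate for the exponential mapping, polynomial approximation, and a quantitative use of H\"ormander's condition.
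\end{abstract}

\section{Introduction}

In all that follows, $M$ is a connected manifold of dimension $n\geq2$, and smooth means $C^\infty$. Lipschitz conditions, Hausdorff dimensions and the Hausdorff measures $\HH^k$ refer to charts or to an auxiliary Riemannian metric.

\subsection{The size of the cut locus}

The cut locus of a point in a smooth compact Riemannian manifold need not be triangulable \cite{GS}, but its measure $\HH^{n-1}$ is always finite. This was proved for surfaces by Hebda \cite{Hebda} and Itoh \cite{Itoh}. Itoh and Tanaka \cite{IT01} proved it in every dimension by showing that the cut time is a Lipschitz function of the initial direction. Li and Nirenberg \cite{LN} established the same properties for Finsler metrics and Hamilton--Jacobi equations (see also \cite{CaR}).

In their work on stabilization, Rifford and Tr\'elat \cite{RT} proved that, in the absence of singular minimizing paths, the sub-Riemannian cut locus has Hausdorff dimension at most $n-1$. They raised the problem of studying the regularity of the cut time and of obtaining the finiteness theorem in this setting \cite[\S2.2.3]{RT}. For real-analytic structures without singular minimizing paths, local finiteness away from the base point follows from subanalyticity \cite{Ag98}. For smooth ones the distance is semiconcave away from the base point \cite{CR,FR}, and the cut locus is the set where it fails to be semiconvex \cite{BR}. However, semiconcavity only bounds the integral over the cut locus of the jump of the differential, and this jump can tend to zero near conjugate points. To our knowledge the problem was open even for smooth contact structures in dimension three.

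\subsection{Sub-Riemannian geometry}

We refer to \cite{ABB,Rif} for the notions recalled here. Let $\Delta$ be a smooth distribution of rank $m\leq n$ on $M$. We assume that it is \textit{nonholonomic}, that is, the iterated Lie brackets of its sections span $TM$. It has \textit{step two} if $m<n$ and $\Delta+[\Delta,\Delta]=TM$. It is \textit{fat} if $\Delta(x)+[X,\Delta](x)=T_xM$ for every $x$ and every section $X$ with $X(x)\neq0$. Contact distributions are fat. Let $g$ be a smooth metric on $\Delta$, and assume that the associated distance $d$ is complete.

Fix $\bar x\in M$. The horizontal paths $\gamma:[0,1]\to M$ starting at $\bar x$, with finite energy $\JJ(\gamma)=\frac12\int_0^1g(\dot\gamma,\dot\gamma)\,dt$, form a Hilbert manifold. A path is \textit{singular} if it is a critical point of the end-point mapping $E(\gamma)=\gamma(1)$. Set
$$V(x):=\tfrac12d(\bar x,x)^2=\min\{\JJ(\gamma)\mid E(\gamma)=x\}.$$
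A path realizing this minimum is \textit{minimizing}. In a local orthonormal frame $X_1,\dots,X_m$ of $\Delta$, the Hamiltonian is $H(x,\psi)=\frac12\sum_i(\psi\cdot X_i(x))^2$. Its trajectories, the \textit{normal extremals}, are defined for all times. A path $\gamma$ has a normal lift ending at the covector $\zeta$ if and only if $d\JJ(\gamma)=\zeta\circ dE(\gamma)$. We write $\gamma_p$ for the projection of the normal extremal starting at $p\in T^*_{\bar x}M$. If $H(\bar x,p)=1/2$, the \textit{cut time} of $p$ is
$$t_{cut}(p):=\sup\{t>0\mid d(\bar x,\gamma_p(t))=t\}\in(0,\infty].$$

The \textit{cut locus} $\Cut(\bar x)$ is the closed set of points having no neighborhood on which $V$ is smooth. A point $x\neq\bar x$ belongs to it exactly when it is reached by several minimizing paths, or by a singular one, or is conjugate to $\bar x$ along one \cite[Chapter 11]{ABB}. When no nontrivial singular path is minimizing, these are the points $\gamma_p(t_{cut}(p))$, see \cite{RT}.

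\subsection{The main results}

Let $\UU$ be the open set of points of $M\setminus\{\bar x\}$ near which $V$ is Lipschitz.

\begin{theorem}\label{THM1}
Let $(M,\Delta,g)$ be a smooth complete sub-Riemannian manifold, and let $\bar x\in M$.
\begin{itemize}
\item[(i)] Every compact subset of $\Cut(\bar x)\cap\UU$ has finite measure $\HH^{n-1}$.
\item[(ii)] Outside a relatively closed subset of Hausdorff dimension at most $n-2$, the set $\Cut(\bar x)\cap\UU$ is a smooth hypersurface transverse to $\Delta$. Each point of this hypersurface is reached by exactly two minimizing paths. Both are nonsingular, and the point is conjugate to $\bar x$ along neither.
\end{itemize}
\end{theorem}

\begin{remark}
One has $\UU=M\setminus\{\bar x\}$ if no nontrivial singular path is minimizing, which is the generic situation for $m\geq3$ \cite{CJT}. The same holds if no nontrivial minimizing path satisfies the Goh condition \cite{AL,Rif}. Singular minimizing paths are thus allowed in Theorem \ref{THM1}. By (ii), those of their endpoints which lie in $\UU$ form a set of dimension at most $n-2$.
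\end{remark}

When $m<n$ the cut locus accumulates at $\bar x$, and this point requires a separate study.

\begin{theorem}\label{THM2}
Assume in addition that $\Delta$ has step two. Then $\Cut(\bar x)$ has locally finite measure $\HH^{n-1}$ in $M$, and there is $C>0$ such that, for all small $r$,
$$\HH^{n-1}\big(\{x\in\Cut(\bar x)\mid d(\bar x,x)\leq r\}\big)\leq Cr^{2n-m-2}.$$
In particular, $\HH^{n-1}(\Cut(\bar x))<\infty$ if $M$ is compact.
\end{theorem}

The next result shows that $\UU$ cannot be replaced by $M\setminus\{\bar x\}$ in Theorem \ref{THM1}. It also shows that the absence of singular minimizing paths does not suffice for global finiteness.

\begin{theorem}\label{THM3}
\begin{itemize}
\item[(i)] There are a smooth sub-Riemannian structure of rank two on the torus $\T^3$ and a point $\bar x$ such that $\Cut(\bar x)$ has infinite measure $\HH^2$ in a compact subset of $\T^3\setminus\{\bar x\}$.
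\item[(ii)] There are a smooth sub-Riemannian structure of rank three on $\T^4$, for which no nontrivial singular path is minimizing, and a point $\bar x$ such that $\Cut(\bar x)$ has infinite measure $\HH^3$ in every neighborhood of $\bar x$.
\end{itemize}
\end{theorem}

Our last result concerns the cut time.

\begin{theorem}\label{THM4}
If $\Delta$ is fat, then $t_{cut}$ is locally H\"older continuous with exponent $1/3$ on the open set where it is finite. On some compact quotient of the three-dimensional Heisenberg group, it is not locally H\"older continuous with any larger exponent.
\end{theorem}

\begin{remark}
Lipschitz continuity fails because two minimizing paths can reach a point with the same velocity. The cut locus is then tangent to $\Delta$. To prove Theorem \ref{THM1} we split it into two parts. Where it is sufficiently transverse to $\Delta$, its area is controlled by the measure of the initial directions, as in Riemannian geometry. We approximate the rest by semialgebraic hypersurfaces, following the method of Yomdin \cite{Yom}. A semialgebraic hypersurface which is almost tangent to a nonholonomic distribution has small area, with an exponent independent of its degree. This gain exceeds the loss in the approximation.
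\end{remark}

\subsection{Application to the stabilization problem}

When no nontrivial singular path is minimizing, the repulsive stabilizing section of \cite[Theorem 1]{RT} is minus the horizontal gradient of $V$, and it is smooth outside $\mathcal S=\Cut(\bar x)\cup\{\bar x\}$. Our results show that $\mathcal S$ has locally finite measure $\HH^{n-1}$ in $M\setminus\{\bar x\}$, and in $M$ if $\Delta$ has step two. Outside a set of dimension at most $n-2$, it is a smooth hypersurface, up to which the section is smooth on each side. By (\ref{angle}) below, the section points transversally away from this hypersurface on both sides.

\section{Proof of the main results}

Section \ref{secprel} collects the tools that we need. Theorem \ref{THM1} is proved in Section \ref{sec1}, with enough uniformity in the constants to deduce Theorem \ref{THM2} by rescaling in Section \ref{sec2}. Sections \ref{sec3} and \ref{sec4} contain the proofs of Theorems \ref{THM3} and \ref{THM4}. The letters $c,C$ denote positive constants which may change from line to line.

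\subsection{Preliminaries}\label{secprel}

\subsubsection{Minimizing covectors}

For $p\in T^*_{\bar x}M$, let $(e(p),\xi(p))$ be the value at time $1$ of the normal extremal starting at $p$, and set $S(p):=H(\bar x,p)$. Thus $e$ is the exponential mapping, $\gamma_p(t)=e(tp)$, and $\JJ(\gamma_p)=S(p)$. We have $V(e(p))\leq S(p)$, and we say that $p$ is \textit{minimizing over} $e(p)$ when equality holds. We say that $p$ is \textit{critical} if $de(p)$ is not invertible. The mapping $(e,\xi)$ is a proper embedding. In a chart, one has
\begin{gather}
dS=\xi\cdot de,\qquad d\xi(v)\cdot de(w)=d\xi(w)\cdot de(v),\label{lag}\\
de(p)\,p=\sum_i\big(\xi\cdot X_i(e)\big)X_i(e),\qquad 2S=\sum_i\big(\xi\cdot X_i(e)\big)^2.\label{rad}
\end{gather}
The first identity is the first variation formula, and the second is its exterior derivative. We use the following standard facts (see \cite{Ag98,ABB,Rif}, and \cite{NSW} for the last one).
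\begin{itemize}
\item[(F1)] If $V$ is differentiable at $y$, every minimizing path to $y$ has a normal lift ending at $dV(y)$. In particular this path is unique.
\item[(F2)] A nonsingular minimizing path has a unique normal lift. If $\gamma_p$ is singular, there is $k\neq0$ such that $\gamma_{p+\tau k}=\gamma_p$ on $[0,1]$ for all $\tau$, so that $p$ is critical.
\item[(F3)] If all minimizing paths to $y$ are nonsingular, then $V$ is Lipschitz near $y$, and the minimizing covectors over some neighborhood of $y$ form a bounded set.
\item[(F4)] If the brackets of length at most $s$ span the tangent space, then locally $d(x,y)\leq C|x-y|^{1/s}$. The estimate is uniform for frames depending smoothly on a parameter in a compact set, provided that they all satisfy this assumption.
\end{itemize}
The next lemma is the usual source of semiconcavity \cite{CR,RT}. Its proof is recalled in the Appendix.

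\begin{lemma}\label{support}
Let $p$ be minimizing, with $\gamma_p$ nonsingular. In a chart around $e(p)$ there is $C>0$ such that, for $q$ near $p$ and $x$ near $e(p)$,
$$V(x)\leq S(q)+\xi(q)\cdot(x-e(q))+C|x-e(q)|^2.$$
\end{lemma}

\subsubsection{Critical values and characteristic points}

By the Sard--Federer theorem \cite[Theorem 3.4.3]{Fed}, a smooth mapping sends the set where its rank is at most $k$ to a set of Hausdorff dimension at most $k$.

A point $y$ of a hypersurface $W$ is \textit{characteristic} if $\Delta(y)\subset T_yW$. The following observation goes back to Derridj \cite{Der}. We count the $X_i$ among their iterated brackets.

\begin{lemma}\label{derridj}
Let $y$ be a characteristic point of $W=\{w=0\}$, where $w$ is smooth and $dw\neq0$. There is an iterated bracket $Y$ of the $X_i$ such that the restriction of $Yw$ to $W$ vanishes at $y$ and has a nonzero differential there. In particular, the characteristic points of $W$ form a set of dimension at most $n-2$.
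\end{lemma}

\begin{proof}
Assume the contrary. If two brackets $Y,Z$ are tangent to $W$ at $y$, then $[Y,Z]w=Y(Zw)-Z(Yw)$ vanishes at $y$. By induction all brackets are tangent to $W$ at $y$, which contradicts nonholonomy. The last assertion holds because there are countably many brackets.
\end{proof}

\subsubsection{Semialgebraic sets}

\begin{lemma}\label{semialg}
Given integers $k,N,D$, there is $C>0$ with the following properties.
\begin{itemize}
\item[(i)] Let $Z\subset\R^k\times\R^N$ be defined by at most $D$ polynomial equations and inequalities of degree at most $D$, and assume that its fibers over $\R^k$ are discrete. There is a nonzero polynomial $\Pi$ on $\R^k$, of degree at most $C$, such that over every open ball disjoint from $\{\Pi=0\}$ the set $Z$ is the union of at most $C$ graphs of continuous mappings.
\item[(ii)] For such a $\Pi$, the points of any unit ball lying within distance $r$ of $\{\Pi=0\}$ form a set of volume at most $Cr$.
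\end{itemize}
\end{lemma}

Part (i) follows from cylindrical decomposition \cite[Chapters 5 and 11]{BPR}, by taking for $\Pi$ a polynomial vanishing on the cells of $\R^k$ which are not open. Part (ii) is a case of Wongkew's theorem \cite{Won}.

\subsection{Proof of Theorem \ref{THM1}}\label{sec1}

\subsubsection{Conjugate points in the cut locus}

In Riemannian geometry the next result is due to Itoh and Tanaka \cite{IT98}. The third step of the proof has no Riemannian counterpart.

\begin{proposition}\label{conj}
The image under $e$ of the set of critical minimizing covectors has Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
By the Sard--Federer theorem it suffices to work near a point where $de$ has rank $n-1$. Choose coordinates $(v,t)\in\R^{n-1}\times\R$ near this point, and a chart of $M$, such that $e(v,t)=(v,f(v,t))$. The critical set is $\{f_t=0\}$. Let $p=(v,t)$ be critical and minimizing, and set $y=e(p)$. The covector $\zeta:=\partial_t\xi(p)$ is nonzero because $(e,\xi)$ is an immersion, and it annihilates the range of $de(p)$ by (\ref{lag}). Hence $\zeta=\zeta_n\nu(p)$, where $\nu:=(-f_v,1)$ and $\zeta_n\neq0$.

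\smallskip\noindent\textit{Step 1: $f_{tt}(p)=0$.} If $\gamma_p$ is singular, then $e$ is constant along a regular curve through $p$, by (F2). So $f(v,\cdot)$ is constant near $t$. If $\gamma_p$ is nonsingular, set $q_\tau=(v,t+\tau)$ and $\Psi(\tau)=S(q_\tau)+\xi(q_\tau)\cdot(y-e(q_\tau))$. By (\ref{lag}),
$$\Psi'(\tau)=\partial_t\xi(q_\tau)\cdot(y-e(q_\tau))=-\tfrac12\zeta_nf_{tt}(p)\tau^2+O(\tau^3).$$
Lemma \ref{support} gives $S(p)=V(y)\leq S(p)-\frac16\zeta_nf_{tt}(p)\tau^3+O(\tau^4)$ for small $\tau$ of both signs. The claim follows.

\smallskip\noindent\textit{Step 2: the case $df_t(p)\neq0$.} Then $p$ lies on the hypersurface $\Gamma=\{f_t=0,\ df_t\neq0\}$. By Step 1, the vector $\partial_t\in\ker de(p)$ is tangent to $\Gamma$. So $e|_\Gamma$ has rank at most $n-2$ at $p$.

\smallskip\noindent\textit{Step 3: the case $df_t(p)=0$.} Let $R$ be the radial vector field of $T^*_{\bar x}M$. Differentiate the first identity of (\ref{rad}) with respect to $t$ at $p$, and apply $\zeta$. Since $\partial_te(p)=0$ and $\zeta\circ de(p)=0$, we obtain
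$$\sum_i(\zeta\cdot X_i(y))^2=\zeta_n\,df_t(p)R=0.$$
Thus $y$ is a characteristic point of the graph of $f(\cdot,t)$. By Lemma \ref{derridj} there is a bracket $Y$ such that the function $a_Y:=\nu\cdot Y(e)$ satisfies $a_Y(p)=0$ and $\partial_va_Y(p)\neq0$. Moreover $\partial_ta_Y(p)=0$, because $f_t$ and $f_{vt}$ vanish at $p$. So $p$ lies on the hypersurface $\Gamma_Y=\{a_Y=0,\ da_Y\neq0\}$, and $e|_{\Gamma_Y}$ has rank at most $n-2$ at $p$.

\smallskip
We conclude by applying the Sard--Federer theorem to $e|_\Gamma$ and to the countably many mappings $e|_{\Gamma_Y}$.
\end{proof}

\subsubsection{Simple points}

A noncritical covector $p_i$ defines, near $e(p_i)$, a smooth \textit{branch} $V_i:=S\circ e^{-1}$, where $e^{-1}$ is the local inverse with values near $p_i$. One has $V\leq V_i$, and $dV_i(e(p_i))=\xi(p_i)$ by (\ref{lag}). We call $y$ \textit{simple} if there are two noncritical minimizing covectors $p_1,p_2$ over $y$ such that $V=\min(V_1,V_2)$ near $y$, and $\xi(p_2)-\xi(p_1)$ does not vanish on $\Delta(y)$.

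\begin{lemma}\label{simple}
Near a simple point $y$, the cut locus is the hypersurface $\{V_1=V_2\}$. It is transverse to $\Delta$ and consists of simple points. The only minimizing paths to $y$ are $\gamma_{p_1}$ and $\gamma_{p_2}$, and they are nonsingular.
\end{lemma}

\begin{proof}
The first two assertions are immediate. A minimizing path $\gamma$ to $y$ is a local minimum of $\max(\JJ-V_1\circ E,\JJ-V_2\circ E)$, and both functions vanish at $\gamma$. Hence a convex combination of their differentials is zero. This means that $\gamma$ has a normal lift ending at $\theta\xi(p_1)+(1-\theta)\xi(p_2)$ for some $\theta\in[0,1]$. The Hamiltonian equals $V(y)$ at this covector and at both $\xi(p_i)$, and it is strictly convex on the segment which joins them. So $\theta\in\{0,1\}$. Nonsingularity follows from (F2).
\end{proof}

From now on, $\Omega$ is an open set whose closure is a compact subset of $\UU$, contained in a chart with an orthonormal frame. By Rademacher's theorem, (F1) and a passage to the limit, there is a compact set $K\subset e^{-1}(\overline\Omega)$ containing a minimizing covector over each point of $\Omega$. Let $\Sigma$ be the set of simple points of $\Omega$ whose two covectors belong to $K$.

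\begin{lemma}\label{rest}
The set $(\Cut(\bar x)\cap\Omega)\setminus\Sigma$ has dimension at most $n-2$.
\end{lemma}

\begin{proof}
Let $y$ belong to this set. By Proposition \ref{conj}, we may assume that no minimizing covector over $y$ is critical. Those lying in $K$ are then finite in number, say $p_1,\dots,p_k$, and by compactness $V=\min(V_1,\dots,V_k)$ near $y$. We have $k\geq2$, and the covectors $dV_i(y)$ are pairwise distinct.

If two of them agree on $\Delta(y)$, then $y$ is a characteristic point of a hypersurface $\{V_i=V_j,\ dV_i\neq dV_j\}$, and Lemma \ref{derridj} applies. Otherwise $k\geq3$, since $y\notin\Sigma$. By (\ref{rad}), the restrictions of $dV_1,dV_2,dV_3$ to $\Delta(y)$ are three distinct points of a sphere, so they are not collinear. Hence $\{V_1=V_2=V_3\}$ is a submanifold of codimension two near $y$. Since countably many branches suffice to represent all noncritical covectors, the lemma follows.
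\end{proof}

\subsubsection{The transverse part}\label{sectrans}

We now estimate $\HH^{n-1}(\Sigma)$ in the chart. Until the end of Section \ref{sec1}, the constants depend only on $n$ and on the following data.
\begin{itemize}
\item[(D1)] A number $\rho>0$, and bounds on the derivatives of each order of $e,\xi,S$ on the $\rho$-neighborhood of $K$, and of the $X_i$ on the $\rho$-neighborhood of $e(K)$.
\item[(D2)] A constant $C_0$ such that $1/C_0\leq|p|\leq C_0$ on $K$, and $|p-q|\leq C_0|\xi(p)-\xi(q)|$ for all $p,q\in K$ with $e(p)=e(q)$.
\item[(D3)] An integer $s$ such that $d(x,y)\leq C_0|x-y|^{1/s}$ on the $\rho$-neighborhood of $e(K)$.
\end{itemize}

For $y\in\Sigma$, set $j_i:=|\det de(p_i)|$, and number the two covectors, in a Borel way, so that $j_1\leq j_2$. Define
$$\zeta:=\xi(p_2)-\xi(p_1),\qquad\delta:=|\zeta|,\qquad\eta^2:=\delta^{-2}\sum_i(\zeta\cdot X_i(y))^2.$$
The covector $\zeta$ is conormal to the cut locus, and $\eta>0$ measures the transversality to $\Delta$. The restrictions of $\xi(p_1)$ and $\xi(p_2)$ to $\Delta(y)$ have the same norm, so (\ref{rad}) yields
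\begin{equation}\label{angle}
d(V_2-V_1)(y)\,\dot\gamma_{p_1}(1)=\zeta\cdot de(p_1)p_1=-\tfrac12\delta^2\eta^2.
\end{equation}

\begin{lemma}\label{jacobian}
On $\Sigma$ one has $j_1\leq C\delta^2$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. The vector $k=p_2-p_1$ has norm comparable to $\delta$. The curve $b(\tau)=e(p_1+\tau k)-y$ vanishes at $\tau=0$ and $\tau=1$, and satisfies $b''=O(\delta^2)$ and $b'''=O(\delta^3)$. Therefore
$$b_0:=de(p_1)k=O(\delta^2),\qquad b(\tau)=\tau(1-\tau)b_0+O(\delta^3).$$
Set $\zeta_0=d\xi(p_1)k=\zeta+O(\delta^2)$. By (\ref{lag}) and an integration by parts,
$$0=S(p_2)-S(p_1)=-\int_0^1\frac{d}{d\tau}\xi(p_1+\tau k)\cdot b(\tau)\,d\tau=-\tfrac16\zeta_0\cdot b_0+O(\delta^4).$$
Again by (\ref{lag}), $\zeta_0\cdot de(p_1)v=d\xi(p_1)v\cdot b_0=O(\delta^2)$ for every unit vector $v$. Write the matrix of $de(p_1)$ in orthonormal bases beginning with $k/|k|$ and $\zeta_0/|\zeta_0|$. Its first row and first column are $O(\delta)$, and their common entry is $O(\delta^2)$. Hence its determinant is $O(\delta^2)$.
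\end{proof}

\begin{lemma}\label{transverse}
The set $\Sigma^{tr}:=\{y\in\Sigma\mid j_1\leq\delta\eta^2\}$ satisfies $\HH^{n-1}(\Sigma^{tr})\leq C$.
\end{lemma}

\begin{proof}
By (\ref{angle}), $V(e(tp_1))\leq V_2(e(tp_1))<S(tp_1)$ for $t>1$ close to $1$. So $p_1$ is the last minimizing covector on its ray, and the mapping $\Theta:y\mapsto p_1/|p_1|$ is injective on $\Sigma$.

The pull-back of the area form of the unit sphere under radial projection is $|p|^{-n}\iota_R\,dp$, where $R$ is the radial field and $dp$ the volume form. Transport this form by the local inverse of $e$, and restrict it to the cut locus, whose unit conormal is $\zeta/\delta$. We find that the Jacobian of $\Theta$ is
$$\frac{|\zeta\cdot de(p_1)p_1|}{\delta\,|p_1|^n\,j_1}=\frac{\delta\eta^2}{2|p_1|^n\,j_1},$$
which is at least $c$ on $\Sigma^{tr}$. Partition $\Sigma^{tr}$ into countably many Borel sets, on each of which $p_1$ is given by one local inverse of $e$. The area formula and the injectivity of $\Theta$ give the result.
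\end{proof}

\subsubsection{The almost characteristic part}

For $\kappa\in\{1,\frac12,\frac14,\dots\}$, let $\Sigma_\kappa$ be the set of points of $\Sigma\setminus\Sigma^{tr}$ where $\kappa\leq\min(j_1,1)<2\kappa$. On this set $j_1\leq C\kappa$ and $\eta^2<j_1/\delta$. Thus, by Lemma \ref{jacobian},
\begin{equation}\label{bad}
j_2\geq j_1\geq\kappa,\qquad\delta\geq c\kappa^{1/2},\qquad\eta\leq C\kappa^{1/4}.
\end{equation}

\begin{proposition}\label{char}
One has $\HH^{n-1}(\Sigma_\kappa)\leq C\kappa^{1/(8s)}$.
\end{proposition}

\begin{proof}
After splitting $\Sigma_\kappa$ into $n$ parts and permuting the coordinates, we may assume that $|\zeta_n|\geq\delta/\sqrt n$ on $\Sigma_\kappa$. We write $x=(x',x_n)$ and $e=(e',e_n)$.

\smallskip\noindent\textit{Step 1: equations for the cut locus.} For $z=(q_1,q_2)\in\R^{2n}$ near $K\times K$, set
$$G'(z)=e'(q_1),\qquad G''(z)=\big(e(q_1)-e(q_2),\,S(q_1)-S(q_2)\big),\qquad f(z)=e_n(q_1).$$
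Then $G=(G',G'')$ takes its values in $\R^{n-1}\times\R^{n+1}$. Where $dG$ is invertible, let $(a_1,\dots,a_{2n})$ be the row vector $df\circ(dG)^{-1}$, and set
$$\nu:=(-a_1,\dots,-a_{n-1},1).$$
When $G''(z)=0$, the covector $\nu(z)$ is conormal to the graph of the function $x'\mapsto f(G^{-1}(x',0))$, where $G^{-1}$ is the local inverse.

Let $Z$ be the set of pairs $z=(p_1,p_2)$ associated with the points $y\in\Sigma_\kappa$. For such a pair $G(z)=(y',0)$. In the local coordinates $x=e(q_1)$, $v=e(q_1)-e(q_2)$, one has $G=(x',v,V_1(x)-V_2(x-v))$. Hence $|\det dG(z)|=j_1j_2|\zeta_n|$ and $\nu(z)=\zeta/\zeta_n$. By (\ref{bad}), on $Z$,
\begin{equation}\label{onZ}
\|dG(z)^{-1}\|\leq C\kappa^{-3},\qquad|\nu(z)|\leq\sqrt n,\qquad|\nu(z)\cdot X_i(e(p_1))|\leq C\kappa^{1/4}.
\end{equation}

\smallskip\noindent\textit{Step 2: polynomial approximation.} Set $\beta=1/(16ns)$ and $D=20/\beta$. Cover $K\times K$ by at most $C\kappa^{-2n\beta}$ cubes which meet it and have side $c_0\kappa^\beta$, where $c_0$ is a small constant. Fix such a cube $Q$, and let $2Q$ be the concentric open cube of double side. Let $\tilde G,\tilde f,\tilde X_i$ be the Taylor polynomials of degree $D$, at the center of $Q$, of $G$, $f$ and $z\mapsto X_i(e(q_1))$. The errors in $C^1(2Q)$ are at most $C_1c_0^D\kappa^{20}$, with $C_1$ independent of $c_0$. Define $\tilde\nu$ from $(\tilde G,\tilde f)$ as $\nu$ was defined from $(G,f)$.

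Let $z\in Z\cap Q$. By (\ref{onZ}), $G$ is injective on a ball of radius $c\kappa^3$ around $z$. If $c_0$ is small enough, the mapping $w\mapsto w-dG(z)^{-1}(\tilde G(w)-G(z))$ is a contraction of a ball of radius $Cc_0^D\kappa^{17}$ around $z$, and this ball is contained in $2Q$. Here again $c$ and $C$ do not depend on $c_0$. The fixed point $\tilde z$ satisfies
$$\tilde G(\tilde z)=G(z),\qquad\det d\tilde G(\tilde z)\neq0,\qquad|\tilde\nu(\tilde z)-\nu(z)|\leq C\kappa^{11}.$$
Two points of $Z\cap Q$ with the same image under $G$ are at distance at least $c\kappa^3$, so $z\mapsto\tilde z$ is injective for $c_0$ small. We now fix $c_0$. For a suitable constant $C_2$, all the points $\tilde z$ belong to
$$\tilde Z:=\big\{z\in2Q\ \big|\ \tilde G''=0,\ \det d\tilde G\neq0,\ |\tilde\nu|<C_2,\ |\tilde\nu\cdot\tilde X_i|<C_2\kappa^{1/4}\text{ for all }i\big\}.$$
This set is a submanifold, and $\tilde G':\tilde Z\to\R^{n-1}$ is a local diffeomorphism. After clearing denominators, we can apply Lemma \ref{semialg} to $\{(\tilde G'(z),z)\mid z\in\tilde Z\}$, with a number of polynomials and degrees bounded in terms of $n$ and $s$. Let $\Pi$ be the resulting polynomial on $\R^{n-1}$.

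Let $\Sigma_{\kappa,Q}$ be the part of $\Sigma_\kappa$ corresponding to $Z\cap Q$. The projection $y\mapsto y'$ maps it into $\tilde G'(\tilde Z)$, with Jacobian at least $1/\sqrt n$, and with at most $C$ preimages of each point outside the null set $\{\Pi=0\}$. By the area formula,
\begin{equation}\label{proj}
\HH^{n-1}(\Sigma_{\kappa,Q})\leq C\,\mathrm{vol}\big(\tilde G'(\tilde Z)\big).
\end{equation}

\smallskip\noindent\textit{Step 3: use of nonholonomy.} Let $r_0$ be a small constant. Suppose that an open ball $B$ of radius $r\leq r_0$, centered at a point $x_0'\in\tilde G'(\tilde Z)$, does not meet $\{\Pi=0\}$. Then $\tilde G'$ has a continuous section $\sigma:B\to\tilde Z$, which is smooth since $\tilde G'$ is a local diffeomorphism. On $B\times\R$ define
$$w(x):=x_n-\tilde f(\sigma(x')),\qquad\text{so that}\qquad dw(x)=\tilde\nu(\sigma(x')).$$
On $\{w=0\}$ one has $X_i(x)=\tilde X_i(\sigma(x'))+O(\kappa^{20})$, and therefore $|X_iw|\leq C\kappa^{1/4}$. Let $x_0$ be the point of $\{w=0\}$ above $x_0'$. Since $dw$ is bounded and independent of $x_n$, we infer that
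$$|X_iw|\leq C\big(\kappa^{1/4}+|w|\big)\quad\text{on the ball of radius $r$ around }x_0.$$
A horizontal path of length at most $cr$ starting at $x_0$ stays in this ball. By Gronwall's lemma, $|w|\leq C\kappa^{1/4}$ along it. On the other hand, by (D3), one such path reaches a point $x_0+(0,c'r^s)$, where $w=c'r^s$. Hence $r\leq C\kappa^{1/(4s)}$.

If $C\kappa^{1/(4s)}<r_0$, this shows that $\tilde G'(\tilde Z)$ lies within distance $C\kappa^{1/(4s)}$ of $\{\Pi=0\}$. Since $\tilde G'(\tilde Z)$ has bounded diameter, Lemma \ref{semialg} gives
$$\mathrm{vol}\big(\tilde G'(\tilde Z)\big)\leq C\kappa^{1/(4s)}.$$
For the other values of $\kappa$ this bound is trivial. Summing (\ref{proj}) over the $C\kappa^{-1/(8s)}$ cubes proves the proposition.
\end{proof}

\subsubsection{Conclusion: proof of Theorem \ref{THM1}}

By Lemmas \ref{rest} and \ref{transverse} and Proposition \ref{char},
\begin{equation}\label{total}
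\HH^{n-1}(\Cut(\bar x)\cap\Omega)\leq C+C\sum_{k\geq0}2^{-k/(8s)}<\infty,
\end{equation}
with a bound depending only on (D1)--(D3). This proves (i). Assertion (ii) follows from Lemmas \ref{simple} and \ref{rest}, the exceptional set being the set of points of $\Cut(\bar x)\cap\UU$ which are not simple. \hfill$\Box$

\subsection{Proof of Theorem \ref{THM2}}\label{sec2}

Agrachev and Lee \cite{AL} proved that, for a distribution of step two, $V$ is locally Lipschitz on all of $M$, including at $\bar x$. In view of Theorem \ref{THM1}, it remains to prove the estimate near $\bar x$.

Choose coordinates $(x^h,x^v)\in\R^m\times\R^{n-m}$ centered at $\bar x$, with $\Delta(\bar x)=\R^m\times\{0\}$, and set $D_r(x^h,x^v)=(rx^h,r^2x^v)$. In the chart $D_r^{-1}$, the metric $r^{-2}g$ has the orthonormal frame
$$X_i^r(x)=\big(X_i^h(D_rx),\ r^{-1}X_i^v(D_rx)\big).$$
Since $X_i^v(0)=0$, this frame extends smoothly to $r=0$, and paths of bounded length starting at the origin stay in a bounded set, uniformly for small $r$. The limit frame has step two, because $[X_i^0,X_j^0]=(0,[X_i,X_j]^v(0))$.

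Let $\Omega_r=\{r/2<d(\bar x,\cdot)<2r\}$. By the Lipschitz bound on $V$, every $y\in\Omega_r$ is reached by a minimizing path with a normal lift whose final covector $\xi$ satisfies $|\xi|\leq C$ and $|\xi\cdot X_i|\leq2r$. For the rescaled metric and in the rescaled chart, the final covector is $\xi^r=r^{-2}D_r^*\xi$, and
$$|\xi^r\cdot X_i^r|=r^{-1}|\xi\cdot X_i|\leq2,\qquad|\xi^r\cdot[X_i^r,X_j^r]|=|\xi\cdot[X_i,X_j]|\leq C.$$
So $\xi^r$ is bounded independently of $r$. So is the initial covector, because the lift solves a linear equation with bounded coefficients. We can thus take for $K$ the set of covectors in a fixed ball whose image lies in $\overline{\Omega_r}$. They satisfy $S\geq1/8$ for the rescaled metric. The smooth dependence on $r\geq0$ of the Hamiltonian flow and of its inverse, together with (F4), shows that (D1)--(D3) hold uniformly for small $r$, with $s=2$.

By (\ref{total}), the set $D_r^{-1}(\Cut(\bar x)\cap\Omega_r)$ has measure at most $C$. Up to a null set it is a hypersurface. The mapping $D_r$ multiplies the area of hypersurfaces by at most the product of its $n-1$ largest eigenvalues, which is $r^{2n-m-2}$. Since $2n-m-2>0$, it remains to sum over $r,r/2,r/4,\dots$ \hfill$\Box$

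\subsection{Proof of Theorem \ref{THM3}}\label{sec3}

\subsubsection{A three-dimensional example}

Exponentially small terms are known to appear near singular minimizing paths in the Martinet case \cite{ABCK}. We use a similar effect to make the beginning of a minimizing path almost insensitive to one coordinate of its endpoint.

On $\T^3$, with coordinates $(x,y,z)$ and $\bar x=0$, consider the orthonormal frame $\partial_x+A\,\partial_z$, $\partial_y$. Let $A_0(y)$ be a smooth periodic function, equal to $-y^4$ near $0$, whose derivative vanishes nowhere to infinite order. For $A=A_0$ the distribution is nonholonomic. Fix a small $\ell>0$ and smooth functions $\alpha,\chi\geq0$ of $x$ such that
\begin{itemize}
\item $\alpha=0$ for $x\leq\ell$, and $\alpha=\alpha_0>0$ is constant for $x\geq2\ell$;
\item $\chi=0$ for $x\leq4\ell$, and $\chi>0$ for $x>4\ell$.
\end{itemize}
Set $\varphi(z)=\exp(-|z|^{-1/8})\sin(1/z)$, which is smooth and flat at $0$. Using a cutoff, we modify $A_0$ in the Euclidean ball of radius $40\ell$ so that, in the ball of radius $20\ell$,
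\begin{equation}\label{defA}
A=-y^4+\alpha(x)\big(y-\chi(x)\varphi(z)\big)^2.
\end{equation}
Multiplying $\alpha$ by a small constant makes this modification arbitrarily small in $C^\infty$, so the distribution remains nonholonomic. Paths of length less than $10\ell$ starting at $0$ stay in the region where (\ref{defA}) holds.

We study endpoints $(x_1,y_1,z_1)$ such that
\begin{equation}\label{endpoints}
6\ell\leq x_1\leq7\ell,\qquad z_1=-a^4,\qquad|y_1|\leq a^4,
\end{equation}
where $a>0$ is small. The constants may depend on $\ell,\alpha,\chi$, and $O(a^\infty)$ means $O(a^k)$ for every $k$.

\begin{lemma}\label{shape}
For $a$ small, every minimizing path to a point (\ref{endpoints}) is nonsingular and is a graph $(x,y(x),z(x))$ over $[0,x_1]$, with $\max|y|\geq ca$. On $[2\ell,x_1]$ it satisfies
\begin{equation}\label{ode}
-y''+q_1y=q_2\,\chi(x)\varphi(z(x)),\qquad ca^{-2}\leq q_1(x),q_2(x)\leq Ca^{-2}.
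\end{equation}
On $[3\ell,x_1]$, one has $|y|\leq|y_1|+O(a^\infty)$ and $|z-z_1|\leq Cy_1^2+O(a^\infty)$.
\end{lemma}

\begin{proof}
Let $b\neq0$ be a smooth function supported in $(0,\ell)$. Follow the graph of $\tau b$ up to $x=x_1$, then move along $\partial_y$ to $y_1$. At $x=\ell$ the horizontal lift has $z=-\tau^4\int b^4$, and afterwards $dz/dx=\alpha\chi^2\varphi(z)^2$. So it ends at $z_1$ for some $\tau=O(a)$, and its length is at most $x_1+Ca^2$.

Parametrize a minimizing path by arc length $t\in[0,L]$, with $\dot x=\cos\theta$ and $\dot y=\sin\theta$. The comparison above gives
\begin{equation}\label{excess}
\int_0^L(1-\cos\theta)\,dt\leq Ca^2.
\end{equation}
Hence $\int\sin^2\theta\leq Ca^2$ and $\mu:=\max|y|\leq Ca$. Since $|\dot z|\leq C(a^2+|z|)$, we get $|z|\leq Ca^2$. So $\varphi(z)$ and $\varphi'(z)$ are $O(a^\infty)$ along the path. Moreover,
$$a^4=-\int A\cos\theta\leq\int y^4+\int\alpha(y-\chi\varphi)^2(1-\cos\theta)\leq C\mu^4+C\mu^2a^2+O(a^\infty).$$
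Thus $\mu\geq ca$, and $\int\sin^2\theta\geq ca^2$ by the Cauchy--Schwarz inequality.

Along the path $yA_y=2A-2y^4+O(a^\infty)$. By (\ref{excess}), $-Ca^6\leq\int y^4\cos\theta\leq Ca^4$. Therefore
$$-Ca^4\leq I:=\int yA_y\cos\theta\,dt\leq-a^4.$$
A nontrivial singular path lies in $\{A_y=0\}$, so our path is nonsingular and has a normal lift. If $-\lambda$ is the $z$-component of this lift, Hamilton's equations give
$$\dot\theta=\lambda A_y,\qquad\dot\lambda=-\lambda A_z\cos\theta.$$
In particular $\lambda=\lambda(0)(1+O(a^\infty))$. Integrating the derivative of $y\sin\theta$, we find
$$y_1\sin\theta(L)=\int\sin^2\theta\,dt+\lambda(0)\big(I+O(a^\infty)\big),$$
so that $ca^{-2}\leq\lambda\leq Ca^{-2}$. It follows that $|\dot\theta|\leq C/a$. If $\cos\theta\leq1/2$ at some time, the integral in (\ref{excess}) is then at least $ca$, which is impossible for small $a$.

Hence the path is a graph, and $y''=\lambda A_y/\cos^3\theta$. This is (\ref{ode}), with $q_1=\lambda(2\alpha_0-4y^2)/\cos^3\theta$ and $q_2=2\alpha_0\lambda/\cos^3\theta$. By the maximum principle, $|y|\leq|y_1|+Cae^{-c(x-2\ell)/a}+O(a^\infty)$ on $[2\ell,x_1]$. The last two estimates follow, since $z'=A$.
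\end{proof}

Set $z^{(k)}=-1/(k\pi+\pi/2)$.

\begin{lemma}\label{sign}
There is $c_1>0$ such that, for $k$ large, $6\ell\leq x_1\leq7\ell$ and $|y_1|\leq c_1/k$, every minimizing path to $(x_1,y_1,z^{(k)})$ satisfies $(-1)^{k+1}y(4\ell)>0$.
\end{lemma}

\begin{proof}
If $c_1$ is small and $k$ is large, Lemma \ref{shape} gives $|1/z-1/z^{(k)}|\leq1$ on $[3\ell,x_1]$. On this interval we thus have $(-1)^{k+1}\varphi(z)\geq c\exp(-2a^{-1/2})$. Let $\mathcal G>0$ be the Dirichlet Green function of $-d^2/dx^2+q_1$ on $[3\ell,x_1]$. By (\ref{ode}) and the maximum principle, there is $c_2>0$ such that
$$y(4\ell)=\int_{3\ell}^{x_1}\mathcal G(4\ell,x)\,q_2\,\chi\,\varphi(z)\,dx+O(e^{-c_2/a}).$$
Comparison with the constant potential $Ca^{-2}$ gives $\mathcal G(4\ell,x)\geq ca\,e^{-C_3(x-4\ell)/a}$ on $[4\ell,5\ell]$. Fix $\tau\in(0,\ell/2)$ with $2C_3\tau<c_2$. The integrand has the sign $(-1)^{k+1}$ wherever it is nonzero. The interval $[4\ell+\tau,4\ell+2\tau]$ contributes at least $c\exp(-2C_3\tau/a-2a^{-1/2})$ in absolute value, and this dominates the error term.
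\end{proof}

Let $6\ell\leq x_1\leq7\ell$ and $|y_1|\leq c_1/(k+1)$. We claim that, for $k$ large, the segment from $(x_1,y_1,z^{(k)})$ to $(x_1,y_1,z^{(k+1)})$ meets the cut locus. If not, (F1) shows that the minimizing path to a point of this segment is unique and depends continuously on the point. By Lemma \ref{sign}, one of these paths has $y(4\ell)=0$. The function $A$ is even in $y$ for $x\leq4\ell$, so changing the sign of $y$ on $[0,4\ell]$ gives a minimizing path with the same endpoint. It differs from the first one, because $\max|y|\geq ca$ while $y=O(a^4)$ on $[3\ell,x_1]$. This contradiction proves the claim.

The cut points so obtained in the slab $z^{(k)}\leq z\leq z^{(k+1)}$ project onto a rectangle of area at least $c/k$. Summing over even $k$, we find a set of infinite measure $\HH^2$ in $\{6\ell\leq x\leq7\ell\}$. This proves (i).

\subsubsection{Removing the singular minimizing paths}

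Let $\mathbf X$ be a global nonholonomic orthonormal frame on a compact manifold. Denote by $\mathfrak m_r(\mathbf X)$ the measure $\HH^{n-1}$ of the set of simple points at distance less than $r$ from $\bar x$. It depends only on the frame in the region reached by paths of length less than $r$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lsc}
The function $\mathfrak m_r$ is lower semicontinuous for the $C^\infty$ topology.
\end{lemma}

The cut points found above belong to $\UU$, by Lemma \ref{shape} and (F3). By Lemma \ref{rest}, almost all of them are simple. Take the product with a circle, with coordinate $w$ and unit field $\partial_w$. For $w$ small, $V$ is replaced by $V+w^2/2$, so the points lying above simple points are simple. The resulting frame on $\T^4$ therefore satisfies
\begin{equation}\label{infinite}
\mathfrak m_{10\ell}=\infty,
\end{equation}
however small $\ell$ and $\alpha$ are.

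Let $\mathbf X^0=(\partial_x+A_0\partial_z,\partial_y,\partial_w)$. Let $\mathcal F_0$ be the set of nonholonomic frames of rank three on $\T^4$ which coincide with $\mathbf X^0$ near $\bar x=0$, and let $\mathcal F$ be its closure in the open set of nonholonomic frames. Then $\mathcal F$ is a Baire space. The set
$$\mathcal A_j:=\{\mathbf X\in\mathcal F\mid\mathfrak m_{1/j}(\mathbf X)>j\}$$
is open by Lemma \ref{lsc}. It is dense: given a frame in $\mathcal F_0$, make the modification (\ref{defA}) with a cutoff in a small ball of $\T^4$ where the frame equals $\mathbf X^0$, take $\alpha$ small, and use (\ref{infinite}).

By a theorem of Chitour, Jean and Tr\'elat \cite{CJT}, in rank at least three there is an open dense set of pairs $(\Delta,g)$, for the $C^\infty$ topology, without nontrivial singular minimizing paths. The mapping from frames to pairs is continuous and open, so the corresponding set $\mathcal W$ of frames on $\T^4$ is open and dense. Let $F_j$ be the complement of the closed Euclidean ball of radius $1/j$ around $\bar x$. Let $\mathcal B_j$ be the set of frames in $\mathcal F$ which agree on $F_j$ with an element of $\mathcal W$. It is open because $\mathcal W$ is open. It is also dense. Indeed, let $\vartheta$ be a smooth function equal to $1$ on $F_j$ and to $0$ near $\bar x$. If $\mathbf X\in\mathcal F_0$ and $\mathbf X'\in\mathcal W$ is close to $\mathbf X$, then $\mathbf X+\vartheta(\mathbf X'-\mathbf X)\in\mathcal B_j$.

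By Baire's theorem, some frame belongs to all the sets $\mathcal A_j$ and $\mathcal B_j$. Its cut locus has infinite measure in every neighborhood of $\bar x$. Suppose that it had a nontrivial singular minimizing path. This path meets some $F_j$. For a sufficiently short subarc in $F_j$, all shorter competitors also lie in $F_j$. That subarc would then be singular and minimizing for an element of $\mathcal W$, which is impossible. This proves (ii). \hfill$\Box$

\subsection{Proof of Theorem \ref{THM4}}\label{sec4}

\subsubsection{The H\"older estimate}

Assume that $\Delta$ is fat, so that there is no nontrivial singular path. As in \cite{CaR}, the argument relies on semiconcavity.

\begin{lemma}\label{holder}
Let $p_0$ be minimizing, with $S(p_0)>0$. There is $c>0$ such that, for $p$ near $p_0$ and $h>0$ small, the following holds. If $(1+h)p$ is minimizing, then so is every $p'$ with $|p'-p|\leq ch^3$.
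\end{lemma}

\begin{proof}
We work in a chart around $y_0=e(p_0)$. By (F3), the set $K_0$ of minimizing covectors over $y_0$ is compact, and the minimizing covectors over nearby points are close to $K_0$. By Lemma \ref{support}, there are a compact neighborhood $N$ of $K_0$ and a constant $C_1$ such that, for $q\in N$ and $x$ near $y_0$,
$$V(x)\leq U_q(x):=S(q)+\xi(q)\cdot(x-e(q))+C_1|x-e(q)|^2.$$

Let $q\in N$, $y=e(p)$ and $\zeta=dU_q(y)-\xi(p)$. Let $u$ be the control of $\gamma_p$, and let $\Phi_t$ be the flow of $\sum u_i(t)X_i$ from time $1$ to time $t$. Set $Y_i(t)=d\Phi_t(y)^{-1}X_i(\gamma_p(t))$, so that $u_i(t)=\xi(p)\cdot Y_i(t)$. Define
$$v_i(t):=\zeta\cdot Y_i(t),\qquad\Lambda:=\int_1^{1+h}|v|^2dt.$$
The vectors $Y_i(1)=X_i(y)$ and $\dot Y_i(1)=\sum_ju_j(1)[X_j,X_i](y)$ span $T_yM$ by fatness. Hence $|v(1)|+|\dot v(1)|\geq c|\zeta|$. Since $|\ddot v|\leq C|\zeta|$, we get $\Lambda\geq ch^3|\zeta|^2$ for small $h$.

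The trajectory with control $u+v$ on $[1,1+h]$ which ends at $\gamma_p(1+h)$ starts at a point $x=y-\int\sum v_iY_i\,dt+O(h\Lambda)$. Consequently $U_q(x)=U_q(y)-\int(u+v)\cdot v\,dt+O(h\Lambda)$. Since $\gamma_p$ minimizes the energy on $[0,1+h]$,
$$S(p)+\tfrac12\int_1^{1+h}|u|^2dt\leq U_q(x)+\tfrac12\int_1^{1+h}|u+v|^2dt.$$
This gives $U_q(y)-S(p)\geq\Lambda/2-Ch\Lambda\geq ch^3|\zeta|^2$. Now $\zeta=\xi(q)-\xi(p)+2C_1(e(p)-e(q))$, and $(e,\xi)$ is an embedding. Therefore
\begin{equation}\label{breg}
B(q,p):=U_q(e(p))-S(p)+|e(p)-e(q)|^2\geq c_1h^3|q-p|^2\quad\text{for all }q\in N.
\end{equation}

The smooth function $B$ and its derivative in $q$ vanish on the diagonal, by (\ref{lag}). So the derivative of $p\mapsto B(p+k,p)$ is $O(|k|^2)$. Let $p'$ be as in the statement, let $q'$ be minimizing over $e(p')$, and set $k=q'-p'$. The segment from $p+k$ to $q'$ lies in $N$, and by (\ref{breg}),
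$$S(q')-S(p')=B(p'+k,p')\geq\big(c_1h^3-C|p'-p|\big)|k|^2\geq0$$
if $c$ is small. Hence $p'$ is minimizing.
\end{proof}

Let $t_{cut}(\theta_0)<\infty$ and $p_0=t_{cut}(\theta_0)\theta_0$. The cut time is upper semicontinuous, because the minimizing covectors form a closed set. Lemma \ref{holder}, applied with $p=p_0/(1+h)$, shows that it is continuous at $\theta_0$. For $\theta,\theta'$ near $\theta_0$, take $h=C|\theta-\theta'|^{1/3}$ with $C$ large, and $t=t_{cut}(\theta)/(1+h)$. The lemma, applied with $p=t\theta$ and $p'=t\theta'$, gives $t_{cut}(\theta')\geq t_{cut}(\theta)/(1+h)$. Exchanging $\theta$ and $\theta'$ proves the H\"older estimate.

\subsubsection{Optimality of the exponent}

Consider the Heisenberg group $\mathbb H=\R^3$, with the left-invariant orthonormal frame $\partial_x-\frac y2\partial_z$, $\partial_y+\frac x2\partial_z$. In the plane, take the two half circles of radius $1$ which start at $(0,\pm2)$ and reach the origin with velocity $(1,0)$. Their horizontal lifts $\gamma_\pm:[0,\pi]\to\mathbb H$ ending at $0$ start at points $P_\pm$. They make less than a full turn, so they are minimizing and $d_\pm:=d(P_\pm,\cdot)$ is smooth near $0$.

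Let $\Gamma$ be the lattice generated by $P_+P_-^{-1}$ and $(k,0,0)$, with $k$ large. The points of $\Gamma P_-$ project to $k\mathbb Z\times(2+4\mathbb Z)$, and those lying above $(0,\pm2)$ differ from $P_\pm$ by vertical translations in $4k\mathbb Z$. So all of them except $P_\pm$ are at distance at least $6$ from $0$. On $\Gamma\backslash\mathbb H$, the distance from $\bar x=\Gamma P_-$ thus equals $\min(d_+,d_-)$ near the class of $0$.

Set $w=d_+-d_-$. Then $dw(0)\neq0$, because the two extremals are distinct. But the horizontal gradient $\nabla w$ vanishes at $0$, because the final velocities agree. Along $\gamma_+$,
$$\frac{d}{dt}w(\gamma_+(t))=1-g(\nabla d_+,\nabla d_-)=\tfrac12|\nabla w|^2=O\big((t-\pi)^2\big).$$
Let $\theta_+$ be the initial covector of $\gamma_+$, and set $F(\theta,t)=w(e(t\theta))$ near $(\theta_+,\pi)$. Then $F(\theta_+,\pi-h)=O(h^3)$. Also $\partial_\theta F(\theta_+,\pi)\neq0$, since $e$ is a local diffeomorphism at $\pi\theta_+$ and $\partial_tF(\theta_+,\pi)=0$. For each small $h>0$ there is thus $\theta$ with $|\theta-\theta_+|\leq Ch^3$ and $F(\theta,\pi-h)>0$. The covector $(\pi-h)\theta$ is then not minimizing, so that $t_{cut}(\theta)\leq t_{cut}(\theta_+)-h$. This rules out every exponent larger than $1/3$. \hfill$\Box$

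\section{Appendix}

\subsection{Proof of Lemma \ref{support}}

The image of $\gamma_p$ is an arc or a point, so $\Delta$ has an orthonormal frame near it, and nearby paths can be identified with their controls. Let $u_q$ be the control of $\gamma_q$. Choose controls $v_1,\dots,v_n$ whose images under $dE(u_p)$ form a basis. By the implicit function theorem, the equation $E(u_q+\sum a_iv_i)=x$ has a smooth solution $a(q,x)$ near $(p,e(p))$, with $a(q,e(q))=0$. The energy of $u_q+\sum a_i(q,x)v_i$ is a smooth function of $(q,x)$ which is at least $V(x)$. At $x=e(q)$, its value is $S(q)$ and its differential in $x$ is $\xi(q)$. Taylor's formula gives the result. \hfill$\Box$

\subsection{Proof of Lemma \ref{lsc}}

Let $\mathbf X^k\to\mathbf X$ in $C^\infty$, and let $y$ be a simple point for $\mathbf X$, with covectors $p_1,p_2$. For $k$ large, the exponential mapping of $\mathbf X^k$ is a diffeomorphism on fixed neighborhoods of $p_1$ and $p_2$. It defines branches $V_i^k$ which converge smoothly to $V_i$ near $y$, and $V^k\leq\min(V_1^k,V_2^k)$. We claim that equality holds on a fixed neighborhood of $y$ for all large $k$.

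Otherwise, along a subsequence, the inequality is strict at points $y_k\to y$. Let $u_k$ be a minimizing control steering $\bar x$ to $y_k$ for $\mathbf X^k$. The upper limit of the energies of the $u_k$ is at most $V(y)$. A subsequence converges weakly in $L^2$ to a control steering $\bar x$ to $y$ for $\mathbf X$. This control is therefore minimizing, and the norms converge, so the convergence is strong. By Lemma \ref{simple} the limit is the control of $\gamma_{p_1}$, say, which is nonsingular. The differentials of the end-point mappings converge. Hence $u_k$ is nonsingular for large $k$, and its Lagrange multiplier tends to $\xi(p_1)$. The corresponding initial covector tends to $p_1$, so $V^k(y_k)=V_1^k(y_k)$ for large $k$. This contradiction proves the claim.

Near $y$, the simple points of $\mathbf X^k$ thus form the hypersurfaces $\{V_1^k=V_2^k\}$, which converge smoothly to $\{V_1=V_2\}$. Moreover $V^k\to V$ uniformly there. Let $L$ be a compact set of simple points of $\mathbf X$ at distance less than $r$ from $\bar x$. Covering $L$ by finitely many such neighborhoods and using a partition of unity, we obtain $\liminf_k\mathfrak m_r(\mathbf X^k)\geq\HH^{n-1}(L)$. It remains to take the supremum over $L$. \hfill$\Box$

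\end{document}
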